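\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\renewcommand\thesubsection{(\alph{subsection})}
\newtheorem*{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\def\epsilon{\varepsilon}
\newcommand\ee{\mathrm{e}}
\newcommand\ii{\mathrm{i}}
\newcommand\dd{\mathrm{d}}
\newcommand\re{\operatorname{Re}}
\newcommand\im{\operatorname{Im}}

\begin{document}
\title{Pinning beyond all orders: a proof of homoclinic snaking near onset in the Swift--Hohenberg equation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A front between a periodic pattern and a uniform background is expected to remain at rest over an interval of parameter values, and this pinning organises localized states into snakes and ladders. Near onset the interval is exponentially narrow, and our knowledge of it has rested on formal asymptotics.

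This article proves that the cubic--quintic Swift--Hohenberg equation has a pinning interval, two snaking curves and infinitely many ladder branches for every sufficiently small positive cubic coefficient. The width of the interval is determined asymptotically. Its prefactor is a Stokes constant, which is shown to be non-zero by a positivity argument. No part of the proof uses a computer.

\medskip\noindent
\textbf{Keywords: pattern formation, homoclinic snaking, Maxwell point, exponential asymptotics}
\end{abstract}

\section{Introduction}

Driven dissipative systems as different as convecting fluids and optical cavities support steady patches of periodic pattern in an otherwise featureless background. The review by Dawes (2010) traces such localized states to two ingredients, bistability and pinning, and these are understood to very different degrees.

\textit{Bistability} of the pattern and the background follows from a weakly nonlinear calculation near a subcritical Turing instability. On its own it suggests that a front between the two states can be stationary only at the `Maxwell point', where their energies agree.

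\textit{Pinning} is the locking of the front to the pattern behind it (Pomeau 1986), which should widen this point into an interval. Near onset it is invisible at every order of the weakly nonlinear expansion, so that even to show that the interval has positive length requires a lower bound on an exponentially small quantity.

Here I obtain such a bound, and the sharp asymptotics, for the canonical model
\begin{equation}\label{sh}
u_t=-(1+\partial_x^2)^2u+f(u),\qquad f(u)=ru+su^3-u^5,\qquad r<0<s .
\end{equation}
The article is arranged as follows. Section~\ref{sec:recent} discusses earlier work and states the result. Section~\ref{sec:map} reduces the steady problem to a planar map, and section~\ref{sec:split} expresses the splitting of its separatrices in terms of a Stokes constant. Section~\ref{sec:stokes} shows that this constant does not vanish. Fronts, snakes and ladders are constructed in section~\ref{sec:snake}, and section~\ref{sec:conc} concludes.

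\section{Recent progress}\label{sec:recent}

I first recall the two established approaches to the problem; Bramburger et al.\ (2026) give a much fuller survey.

\subsection{Asymptotics}

Following early estimates by Bensimon et al.\ (1988), the exponentially small terms were calculated for the quadratic--cubic equation by Chapman \& Kozyreff (2009), and for \eqref{sh} by Dean et al.\ (2011). The latter is the closest antecedent of this article. It predicts a pinning interval of the form found below, with a prefactor obtained numerically from the late terms of a divergent series. Susanto \& Matthews (2011) reached the same scaling by a variational approximation. These calculations are formal.

\subsection{Spatial dynamics}

Woods \& Champneys (1999) and Coullet et al.\ (2000) explained snaking through a heteroclinic tangle. Beck et al.\ (2009) proved that snakes and ladders exist \emph{provided} that there is a suitable non-degenerate loop of fronts. Such loops have recently been established with computer assistance, for particular Swift--Hohenberg and Gray--Scott examples, by van den Berg et al.\ (2025). A computation of that kind concerns given coefficients and cannot reach the singular limit $s\to0$.

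In related splitting problems the obstacle is a Stokes constant that might vanish. Gaiv\~ao \& Gelfreich (2011) evaluated one numerically for small Swift--Hohenberg pulses. Moutsinas (2016) proved a splitting formula at the $1:3$ resonance, whose geometry resembles that of section~\ref{sec:map}, and which yields splitting if the constant is non-zero. For the H\'enon map, Gelfreich \& Sauzin (2001) deduced non-vanishing from the positivity of a Borel transform. I adapt their idea in section~\ref{sec:stokes}. The complex matching of section~\ref{sec:split} follows the strategy of Lazutkin (see Gelfreich 1999).

\subsection{The main result}

Only steady states are considered from now on, so the letter $t$ is free for other uses. With $F(u)=\int_0^uf$, steady states conserve $H$ and are critical points of the free energy $\int\mathcal L\,\dd x$, where
\[
H=u'u'''-\tfrac12u''^2+u'^2+\tfrac12u^2-F(u),\qquad
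\mathcal L=\tfrac12u''^2-u'^2+\tfrac12u^2-F(u).
\]
Put
\[
\epsilon=(27/160)^{1/2}s,\qquad \delta=r+\epsilon^2,\qquad \mu=\delta/\epsilon^2 .
\]
For small $\epsilon$ and $\mu$ there is a periodic solution with $H=0$ and squared amplitude close to $9s/10$, which I call \emph{the roll}. Its mean free energy vanishes at a single value $r_M=-\epsilon^2+O(\epsilon^4)$, the Maxwell point. Both facts are recovered in section~\ref{sec:map}. A \emph{monotone front} is a steady state that tends to $0$ as $x\to-\infty$, tends to the roll as $x\to+\infty$, and has successive extrema of increasing modulus. The last condition excludes fronts accompanied by additional pulses.

To define the prefactor, consider formal series $v=\sum_{k\ \mathrm{odd}}v_k\ee^{\ii k\theta}$ satisfying
\begin{equation}\label{rec}
\bigl(1-(k+\partial_y)^2\bigr)^2v_k=\tfrac3{10}(v^5)_k,\qquad
v_k=\sum_{n\ge0}v_{n,k}\,y^{-n-1/2},
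\end{equation}
with leading term $2y^{-1/2}\cos\theta$. At each $n\geq1$, equating coefficients gives first the $v_{n,k}$ with $|k|\ge3$. It then gives $v_{n,\pm1}$ from a linear system with eigenvalues $(2n+1)(2n+3)-3$ and $(2n+1)(2n+3)-15$. This is singular only for $n=1$, where I impose $v_{1,1}+v_{1,-1}=0$ and find $v_{1,1}=5/8$. The $v_{n,k}$ are then uniquely determined rational numbers.

\begin{theorem}
The limit $\Lambda=\lim_{n\to\infty}2^nv_{n,1}/(n+2)!$ exists and is positive. There are $s_0,\mu_0>0$ such that for $0<s<s_0$ there is a real-analytic $\pi$-periodic function
\begin{equation}\label{g}
g(t)=r_M-\frac{512\pi\Lambda}{\epsilon}\,\ee^{-2\pi/\epsilon}\bigl(\cos2t+o(1)\bigr)
\end{equation}
with the properties below. The error tends to zero in $C^2$ as $s\to0$. Thus $g$ has one minimum $r_-<r_M$ and one maximum $r_+>r_M$ per period, both non-degenerate.
\begin{enumerate}
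\item[(i)] \emph{Pinning.} For $|\mu|\le\mu_0$, monotone fronts, up to translation and sign, correspond bijectively to the solutions $t \bmod \pi$ of $g(t)=r$. There are two for $r_-<r<r_+$, one at each endpoint, and none otherwise.
\item[(ii)] \emph{Snakes.} There are a curve of even and a curve of odd localized states, parametrised by a length $L\ge L_0(s)$, on which respectively
\[
r=g(L/2)+O(\ee^{-L/C}),\qquad r=g(L/2+\pi/2)+O(\ee^{-L/C})
\]
in $C^2$, with constants depending on $s$. Each curve has infinitely many folds, alternately approaching $r_-$ and $r_+$.
\item[(iii)] \emph{Ladders.} Infinitely many arcs of asymmetric localized states join the two curves. Each runs from near a left-hand fold of one curve to near a right-hand fold of the other.
\end{enumerate}
\end{theorem}

In particular the pinning interval has width
\[
r_+-r_-\sim1024\pi\Lambda\,\epsilon^{-1}\ee^{-2\pi/\epsilon}\qquad(s\to0),
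\]
and the Maxwell point lies asymptotically at its centre.

\section{A map from peak to peak}\label{sec:map}

Passing from one extremum to the next turns a fourth-order equation into an area-preserving map (van den Berg \& Vandervorst 2002). I use coordinates in which this map is analytic at zero amplitude and close to the identity.

\subsection{Construction}

Let $u$ be a steady state with $H=0$ and with a peak of $|u|$ at $x=0$. Set
\[
a=(5/24)^{1/2}u(0)^2,\qquad b=-u'''(0)/u(0).
\]
Then $\phi=u/u(0)$ solves
\begin{gather*}
(1+\partial_x^2)^2\phi=\tilde f(\phi):=r\phi+\tfrac{16}3\epsilon a\phi^3-\tfrac{24}5a^2\phi^5,\\
\phi(0)=1,\quad\phi'(0)=0,\quad\phi''(0)=-(1-r-\tfrac83\epsilon a+\tfrac85a^2)^{1/2},\quad\phi'''(0)=-b .
\end{gather*}
This problem is analytic in small complex $(a,b,\epsilon,r)$. Let $\tau$ be the zero of $\phi'$ near $\pi$. The next peak has coordinates
\[
T(a,b)=\bigl(a\,\phi(\tau)^2,\ -\phi'''(\tau)/\phi(\tau)\bigr).
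\]
Reflection in $x$ gives $RTR=T^{-1}$, where $R(a,b)=(a,-b)$. Since $H=0$, and $u'=0$ at both ends, the first variation of $\int_0^\tau\mathcal L\,\dd x$ is $[-u'''\dd u]_0^\tau$. Hence
\begin{equation}\label{exact}
T^*(b\,\dd a)-b\,\dd a=\dd S,\qquad S=(5/6)^{1/2}\int_0^\tau\mathcal L\,\dd x .
\end{equation}
So $T$ preserves area. The function $S$ is analytic and vanishes on the invariant line $a=0$.

Give $a,b,\epsilon$ weight one and $r$ weight two, and write $O_j$ for analytic terms of weight at least $j$. If $\tilde f=0$ then $\phi=\cos x-\frac12b(\sin x-x\cos x)$ and $\tau=\pi$. In general, therefore,
\begin{equation}\label{tau}
\tau=\pi+O_2,\qquad\phi(\tau)=-1-\tfrac12\pi b+O_2 .
\end{equation}
Multiplying the equation for $\phi$ by $\cos x$ and integrating gives
\[
\phi'''(\tau)=b-\int_0^\pi\tilde f(\cos x)\cos x\,\dd x+O_3=b-\pi\bigl(\tfrac12r+2\epsilon a-\tfrac32a^2\bigr)+O_3 .
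\]
Thus $T=\Phi+O_3$, where $\Phi$ is the time-$\pi$ map of
\begin{equation}\label{K}
\dot a=K_b,\qquad\dot b=-K_a,\qquad K=\tfrac12a\bigl(b^2-(a-\epsilon)^2+\delta\bigr).
\end{equation}

A symmetry improves the error. The problem for $\phi$ is unchanged by $(a,\epsilon)\mapsto(-a,-\epsilon)$. Combining this with $R$ shows that $\Pi:(a,b,\epsilon)\mapsto-(a,b,\epsilon)$ conjugates $T$ to $T^{-1}$, and likewise $\Phi$ to $\Phi^{-1}$. If $T_3$ is the weight-three part of $T-\Phi$, then $T^{-1}=\Phi^{-1}-T_3+O_4$, whereas $\Pi T\Pi=\Phi^{-1}+T_3+O_4$. Hence $T_3=0$ and
\begin{equation}\label{O4}
T=\Phi+O_4 .
\end{equation}

\subsection{The Maxwell point}

For $\mu=0$ the flow \eqref{K} has saddles at $(0,\epsilon)$ and $(\epsilon,0)$, joined by the separatrix $a+b=\epsilon$. On rescaling $(a,b)$ by $\epsilon$, the implicit function theorem gives nearby saddles $Q$ and $P$ of $T$, analytic in small $(\epsilon,\mu)$. In the original variables they are within $O(\epsilon^3)$ of the saddles of the flow. The point $Q$ lies on $a=0$. The point $P=RP$ represents the roll.

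The analogue of $S$ for $\Phi$ is $\int_0^\pi(b\dot a-K)\,\dd t$. It has gradient $O_2$, equals $-\pi K$ at equilibria, and differs from $S$ by $O_5$. Therefore
\begin{equation}\label{SP}
K(P)=\tfrac12\epsilon^3\bigl(\mu+O(|\mu|^2+\epsilon^2)\bigr),\qquad
S(P)=-\tfrac12\pi\epsilon^3\bigl(\mu+O(|\mu|^2+\epsilon^2)\bigr),
\end{equation}
where the brackets are analytic. So $S(P)$ has a unique zero $r_M=-\epsilon^2+O(\epsilon^4)$, and $\partial_rS(P)=-\frac12\pi\epsilon(1+O(\epsilon^2))$ when $\delta=O(\epsilon^4)$.

\subsection{Monotone fronts}

\begin{lemma}\label{lem:window}
There are $\mu_0,M>0$ such that, for $|\mu|\le\mu_0$ and small $\epsilon$, a monotone front can exist only if $|\delta|<M\epsilon^4$. Its peaks form an orbit of $T$ from $Q$ to $P$.
\end{lemma}

\begin{proof}
A front has $H=0$. As $x\to-\infty$ it is asymptotic to a non-zero growing solution of the linearised equation, whose peaks are represented by $Q$. So its peaks lie on the unstable curve of $Q$ in $a>0$.

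In the rescaled variables $T$ is a step of length $\pi\epsilon$ along the $\mu=0$ vector field, with a $C^1$ error $O(\epsilon(\epsilon+|\mu|))$. The cone conditions of the stable manifold theorem therefore hold in fixed neighbourhoods of the saddles, with expansion and contraction by at least $\ee^{\epsilon/C}$. Between these neighbourhoods the orbit follows the separatrix for $O(1/\epsilon)$ steps, arriving arbitrarily near $P$ if $\mu_0$ and $\epsilon$ are small. If it then missed the local stable curve, it would leave along the unstable direction, which is transverse to the lines of constant $a$. In that case $a$ would either decrease or exceed its value at $P$, and both are excluded.

It follows that, in the original variables, the distances from the points of the orbit to $\{Q,P\}$ have sum $O(1)$. By \eqref{O4}, $K\circ T-K=O_6$. This function vanishes at $Q$ and $P$ and has gradient $O(\epsilon^5)$. Summing it along the orbit gives $K(P)=K(P)-K(Q)=O(\epsilon^5)$, so $\mu=O(\epsilon^2)$ by \eqref{SP}.
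\end{proof}

Enlarge $M$ so that $|r_M+\epsilon^2|\le M\epsilon^4/2$. In the next section $r$ is complex with $|\delta|\le2M\epsilon^4$, and all estimates are uniform in $r$.

\section{Splitting of the separatrix}\label{sec:split}

Replace $b$ by $c=a+b-\epsilon$. For $\delta=0$ the flow \eqref{K} becomes
\begin{equation}\label{flow}
\dot a=a(\epsilon-a+c),\qquad\dot c=(2a-\epsilon)c-\tfrac12c^2 ,
\end{equation}
with time-$\pi$ map $\Phi_\epsilon$. The separatrix is $(\alpha,0)$, where $\alpha=\alpha_\epsilon(t)=\epsilon/(1+\ee^{-\epsilon t})$. Its poles nearest the real axis are $\pm t_*$, where $t_*=\ii\pi/\epsilon$.

\subsection{Continuation towards the poles}

For a large fixed $\kappa$ define
\[
\Omega^-=\{z:\re z<|\im z|-\kappa\},\qquad
D^-=\{t:|\im t|<2\pi/\epsilon,\ t\pm t_*\in\Omega^-\}.
\]
Put $\Omega^+=-\Omega^-$, $D^+=-D^-$ and $m(t)=\epsilon+1/\min|t\pm t_*|$. The constants below do not grow when $\kappa$ is increased. Let $T_0$ denote the map at $r=s=0$.

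\begin{lemma}\label{lem:curves}
For small $\epsilon$, the unstable curve of $Q$ and the stable curve of $P$ have parametrisations $\Gamma^-$ and $\Gamma^+$, analytic in $r$ and $t\in D^\pm$ and real for real arguments, such that
\[
\Gamma^\pm(t+\pi)=T\Gamma^\pm(t),\qquad\Gamma^\pm=(a^\pm,c^\pm)=(\alpha,0)+O(m^3).
\]
For real $r$, $a^-$ increases on $t\le1/\epsilon$ and $a^+$ increases on $t\ge-1/\epsilon$. As $\epsilon\to0$, $\Gamma^\pm(t_*+z)\to\gamma^\pm(z)$ locally uniformly in $\Omega^\pm$. Here $\gamma^\pm$ is the unique analytic solution in $\Omega^\pm$ of
\[
\gamma(z+\pi)=T_0\gamma(z),\qquad\gamma=(1/z,0)+O(|z|^{-3}).
\]
\end{lemma}

\begin{proof}
Write $\zeta=(a,c)$. By \eqref{O4}, $T=\Phi_\epsilon+O((\epsilon+|\zeta|)^4)$ on a fixed ball. So the multipliers at $Q$ are $\ee^{\pm\pi\lambda}$ with $\lambda=\epsilon+O(\epsilon^3)$. An affine change $\zeta\mapsto\zeta+O(\epsilon^3+\epsilon^2|\zeta|)$ moves $Q$ to the origin and diagonalises the linear part. Because $T-\mathrm{id}=O_2$, the new map $G$ differs from $\Phi_\lambda$ by $O((\epsilon+|\zeta|)^4)$. The difference vanishes to second order at the origin, so the Schwarz lemma gives
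\begin{equation}\label{G}
G-\Phi_\lambda=O\bigl(|\zeta|^2(\epsilon+|\zeta|)^2\bigr).
\end{equation}

Let $E=|\ee^{\lambda t}|$, which is bounded on $D^-$. There $|\alpha_\lambda|\asymp Em$ and $|\alpha_\lambda'|\asymp Em^2$. Since $|z-j\pi|\ge(|z|+j)/C$ for $z\in\Omega^-$ and $j\ge0$,
\begin{equation}\label{sum}
\sum_{j\ge1}(E^km^l)(t-j\pi)\le C\,(E^km^{l-1})(t)\qquad(k\ge1,\ l\ge2).
\end{equation}
Seek the curve in the form $(\alpha_\lambda,0)+\psi$, with $\psi=(\alpha_\lambda'X,\ Y/\alpha_\lambda')$. The linearisation of \eqref{flow} reads $\dot Y=0$, $\dot X=\alpha_\lambda Y/\alpha_\lambda'^2$. The invariance equation is therefore
\begin{align*}
Y(t+\pi)-Y(t)&=\alpha_\lambda'(t+\pi)\,\mathcal F_2(t),\\
X(t+\pi)-X(t)&=Y(t)\int_t^{t+\pi}\frac{\alpha_\lambda}{\alpha_\lambda'^2}\,\dd t'+\frac{\mathcal F_1(t)}{\alpha_\lambda'(t+\pi)},
\end{align*}
where $\mathcal F=G((\alpha_\lambda,0)+\psi)-\Phi_\lambda(\alpha_\lambda,0)-D\Phi_\lambda(\alpha_\lambda,0)\psi$. Solve these equations by summation from $\re t=-\infty$. By \eqref{sum}, a forcing $\mathcal F=O(E^2m^4)$ produces $Y=O(E^3m^5)$ and $X=O(Em)$, hence $\psi=O(E^2m^3)$.

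By \eqref{G}, $\mathcal F=O(E^2m^4)$ at $\psi=0$. On a fixed ball in the norm $\sup|\psi|/(E^2m^3)$, the pointwise Lipschitz constant of $\mathcal F$ is $O(m^3)$. The iteration thus has Lipschitz constant $O(\sup m^2)$, and is a contraction for large $\kappa$ and small $\epsilon$. Undoing the affine change, and using $\alpha_\lambda-\alpha_\epsilon=O(\epsilon m^2)$, gives $\Gamma^-$. For real $t\le1/\epsilon$, Cauchy's estimate gives $\psi'=O(E^2\epsilon^4)$, which is small compared with $\alpha_\lambda'$. Hence $a^-$ increases.

The involution $\sigma(a,c)=(\epsilon-a+c/2,c)$ reverses \eqref{flow} and exchanges its two saddles. Applying the construction to $\sigma T^{-1}\sigma$ gives a curve $\tilde\Gamma$, and we take $\Gamma^+(t)=\sigma\tilde\Gamma(-t)$.

The same contraction works for $T_0$ on $\Omega^-$, with $\alpha=1/z$, $m=1/|z|$ and $E=1$. Any solution with the stated bound has $X,Y\to0$ as $\re z\to-\infty$. It is therefore the fixed point after an increase of $\kappa$, and so everywhere by analyticity. Finally, $\Gamma^\pm(t_*+z)$ is a normal family, all of whose limits are such solutions.
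\end{proof}

\subsection{A difference equation}

\begin{lemma}\label{lem:diff}
Let $J$ be a real interval and $y_0\in J$. Let $h$ be analytic within distance $2$ of $\ii J$, with $|h(t)|\le\omega(\im t)$, where $\omega(y')\le C\ee^{|y-y'|}\omega(y)$. Then there is a function $\ell$, analytic near $\{0\le\re t\le\pi,\ y=\im t\in J\}$, such that $\ell(t+\pi)-\ell(t)=h(t)$ on $\ii J$ and
\[
|\ell(t)|\le C'\Bigl(\omega(y)+\Bigl|\int_{y_0}^y\omega\Bigr|\Bigr).
\]
\end{lemma}

\begin{proof}
Extend $J$ by $1$ at each finite end to obtain $J'$. For $0<\re t<\pi$ put
\[
\ell(t)=\frac1{2\pi\ii}\int_{\ii J'}h(t')\bigl[\cot(t'-t)-\cot(t'-\pi/2-\ii y_0)\bigr]\dd t'.
\]
Indenting the contour continues $\ell$ across the edges of the strip, and the residue at $t'=t$ gives the equation. The bracket is bounded away from its poles, and decays like $\ee^{-2\varrho}$ when $\im t'$ is at distance $\varrho$ from the interval between $y_0$ and $y$. The bound follows.
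\end{proof}

I shall also use the following consequence. Suppose that $q$ is analytic and tends to zero as $\im t\to-\infty$ in vertical strips. Then in such strips, for $\nu\ne-1$,
\begin{equation}\label{cor}
q(t+\pi)-q(t)=O(|t|^\nu\ee^{-2|t|})\quad\Longrightarrow\quad q=O\bigl((1+|t|^{\nu+1})\ee^{-2|t|}\bigr).
\end{equation}
Indeed, apply the lemma to the increment of $\ee^{2\ii t}q$. The function $\ee^{2\ii t}q-\ell$ is $\pi$-periodic and $o(\ee^{2|t|})$, and hence bounded.

\subsection{The splitting function}

Consider the rectangle $|\re t|\le10$, $|\im t|\le\pi/\epsilon-2\kappa$. There $|\alpha|\asymp m$ and $|\alpha'|\asymp m^2$, and Cauchy's estimates give $\Gamma^{\pm\prime}=(\alpha',0)+O(m^4)$ and $\Gamma^{\pm\prime\prime}=O(m^3)$. By Rouch\'e's theorem the equation $a^+(t+\chi)=a^-(t)$ has a unique solution with $|\chi|<1$. It is analytic, and $\chi=O(m)$. With $\hat t=t+\chi(t)$, define
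\[
d(t)=c^-(t)-c^+(\hat t)=O(m^3),\qquad w(t)=a^{+\prime}(\hat t)\,d(t)=O(m^5).
\]

Let $\Delta=\chi(t+\pi)-\chi(t)$ and $e_2=(0,1)$. Applying $T$ to $\Gamma^-(t)=\Gamma^+(\hat t)+d(t)e_2$ gives
\begin{equation}\label{step}
\Gamma^+(\hat t+\pi+\Delta)-\Gamma^+(\hat t+\pi)+d(t+\pi)e_2=d(t)Ae_2,
\end{equation}
where $A=DT(\Gamma^+(\hat t))+O(d(t))$. The first component of $Ae_2$ is $\pi\alpha+O(m^2)$, so
\begin{equation}\label{chi}
\Delta=\frac{\pi\alpha}{\alpha'^2}\,w\,(1+O(m))=O(d/m).
\end{equation}
Now take the determinant of \eqref{step} with $\Gamma^{+\prime}(\hat t+\pi)=DT\,\Gamma^{+\prime}(\hat t)$. As $\det DT=1$, this gives $a^{+\prime}(\hat t+\pi)\,d(t+\pi)=w(t)+O(m^2d(t)^2)$. Shifting the argument of $a^{+\prime}$ by $\Delta$ changes it by a factor $1+O(d(t))$. Therefore
\begin{equation}\label{w}
w(t+\pi)=w(t)\bigl(1+O(m^3)\bigr).
\end{equation}
The same construction applies to $\gamma^\pm$ far down any vertical strip, with $\alpha=1/z$. It yields functions $\chi_0$, $d_0$ and $w_0$, and the latter is the locally uniform limit of $w(t_*+z)$.

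\begin{lemma}\label{lem:psi}
There is a constant $\Theta$ such that, as $\im z\to-\infty$ in vertical strips,
\begin{equation}\label{w0}
w_0(z)=\ee^{-2\ii z}\bigl(\Theta\,(1+O(|z|^{-2}))+O(\ee^{-2|z|})\bigr).
\end{equation}
There is an analytic function $\Psi(t,r)$, $\pi$-periodic in $t$ and real for real arguments, which is a non-vanishing multiple of $d$ for $0\le t\le\pi$. For $|\im t|\le1$ it satisfies
\begin{align}
\Psi&=\Psi_0(r)+\ee^{-2\pi/\epsilon}\bigl(\Theta\ee^{-2\ii t}+\bar\Theta\ee^{2\ii t}+o(1)\bigr),\label{psi}\\
\pi\Psi_0&=S(P)+O(\epsilon)\bigl(|\Psi_0|+\ee^{-2\pi/\epsilon}\bigr),\qquad\Psi_0=O(\epsilon^5).\label{flux}
\end{align}
\end{lemma}

\begin{proof}
By \eqref{w} and Riemann's extension theorem, $h=\log(w(t+\pi)/w(t))$ is analytic in $(t,r)$ and is $O(m^3)$. (Take $h=0$ if $w\equiv0$.) Lemma~\ref{lem:diff}, with $y_0=0$ and $J=\{|y|\le\pi/\epsilon-3\kappa\}$, gives $\ell=O(m^2)$, real for real arguments. Then $\Psi=w\ee^{-\ell}$ extends to a $\pi$-periodic function $\sum\Psi_n\ee^{2\ii nt}$, which is $O(m^5)$ for $\im t\in J$. In particular
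\[
|\Psi_n|\le C\ee^{-2|n|(\pi/\epsilon-3\kappa)}.
\]

Along any sequence $\epsilon\to0$, with any admissible values of $r$, a subsequence of $\Psi(t_*+z)$ converges for $\im z<-3\kappa$. The limit is $\pi$-periodic, and equals $w_0(1+O(|z|^{-2}))$ for $0\le\re z\le\pi$. It therefore decays, and has the form $\Theta\ee^{-2\ii z}+O(\ee^{-4|\im z|})$. This proves \eqref{w0}, which shows that $\Theta$ is independent of the subsequence. Hence $\ee^{2\pi/\epsilon}\Psi_{-1}\to\Theta$ uniformly in $r$. Since $\Psi_1(r)=\overline{\Psi_{-1}(\bar r)}$, we obtain \eqref{psi}.

For \eqref{flux}, let $\tilde S$ be the function that replaces $S$ in \eqref{exact} when $b\,\dd a$ is replaced by $c\,\dd a$. The two forms differ by an exact form, so we may take $\tilde S=S$ at fixed points. Then
\[
\int_t^{t+\pi}c^-\dd a^-=\tilde S(\Gamma^-(t)),\qquad\int_t^{t+\pi}c^+\dd a^+=\tilde S(\Gamma^+(t))-S(P),
\]
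because in each identity the two sides have the same derivative and the same limit at the saddle. Use the first at $t=0$ and the second at $t=\chi(0)$. The difference of the values of $\tilde S$ is $\int_{TU}c\,\dd a$, where $U$ is the segment from $\Gamma^+(\chi(0))$ to $\Gamma^-(0)$, on which $a$ is constant. Subtraction gives
\[
S(P)=\int_0^\pi d(t)\,a^{-\prime}(t)\,\dd t+\oint c\,\dd a .
\]
The closed contour consists of the arc of $\Gamma^+$ from $\pi+\chi(0)$ to $\pi+\chi(\pi)$, a segment of constant $a$, and $TU$ reversed. By \eqref{chi} and \eqref{w} its length is $O(|d(0)|)$, so it contributes $O(|d(0)|^2)=O(\epsilon|w(0)|)$. On $[0,\pi]$ we have $d\,a^{-\prime}=\Psi(1+O(\epsilon))$, and \eqref{flux} follows.
\end{proof}

\section{The Stokes constant}\label{sec:stokes}

Lemma~\ref{lem:psi} gives no lower bound on the splitting unless $\Theta\ne0$. To prove this I return from the map to the differential equation, where the linear operator is a perfect square. Throughout this section $r=s=0$.

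\subsection{Late terms}

Let $a_0^\pm$ be the first component of $\gamma^\pm$. By \eqref{tau}, the sums
\[
Z^-(t)=t+\sum_{j\ge1}\bigl(\tau(\gamma^-(t-j\pi))-\pi\bigr),\qquad
Z^+(t)=t-\sum_{j\ge0}\bigl(\tau(\gamma^+(t+j\pi))-\pi\bigr)
\]
converge. They satisfy $Z^\pm=t+O(1/|t|)$ and $Z^\pm(t+\pi)=Z^\pm(t)+\tau(\gamma^\pm(t))$, and represent the positions of the peaks. For bounded complex $\theta$, and $z\in\Omega^\pm$ with $\kappa$ increased, put $t=z-\theta$ and
\[
V^\pm(\theta,z)=2\bigl(z\,a_0^\pm(t)\bigr)^{1/2}\phi\bigl(z-Z^\pm(t);\gamma^\pm(t)\bigr),
\]
taking the root near $1$. The definition of $T$ gives $V^\pm(\theta+\pi,z)=-V^\pm(\theta,z)$. Also
\begin{equation}\label{norm}
V^\pm=2\cos\theta+O(|z|^{-1}),\qquad V^\pm(0,z)=2+O(|z|^{-2}),
\end{equation}
the latter because $\phi'(0)=0$. At fixed $t$, the function $(3/10)^{1/4}z^{-1/2}V^\pm$ of $z$ is a steady state of \eqref{sh}. That is,
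\begin{equation}\label{inner}
\bigl(1+(\partial_\theta+\partial_z)^2\bigr)^2(z^{-1/2}V^\pm)=-\tfrac3{10}z^{-5/2}(V^\pm)^5 .
\end{equation}

Write $[V]=V^--V^+$, and similarly for other quantities, near the negative imaginary axis. By \eqref{chi} and \eqref{w0}, the increment of $\chi_0$ is $\ee^{-2\ii t}(\pi\Theta t^3+O(|t|^2))$. Applying \eqref{cor} to $\chi_0-\frac14\Theta t^4\ee^{-2\ii t}$ gives
\[
\chi_0=\ee^{-2\ii t}\bigl(\tfrac14\Theta t^4+O(|t|^3)\bigr).
\]
Since $[\gamma]=\gamma^+(t+\chi_0)-\gamma^+(t)+d_0e_2$, it follows that
\[
[a_0]=-\ee^{-2\ii t}\bigl(\tfrac14\Theta t^2+O(|t|)\bigr),\qquad[\gamma]=O(|t|^2\ee^{-2|t|}).
\]
The increment of $[Z]$ is $O(|[\gamma]|/|t|)$ by \eqref{tau}, so \eqref{cor} gives $[Z]=O(|t|^2\ee^{-2|t|})$. The jump in $V$ is therefore dominated by that of the square root:
\begin{equation}\label{jump}
[V]=\ee^{-2\ii(z-\theta)}\bigl(-\tfrac14\Theta z^3\cos\theta+O(|z|^2)\bigr).
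\end{equation}

If $\Theta=0$, the increment of $\chi_0$ is $O(|t|^3\ee^{-4|t|})$. The same steps then give $\chi_0=O(\ee^{-2|t|})$, $[\gamma]=O(|t|^{-2}\ee^{-2|t|})$ and $[Z]=O(\ee^{-2|t|})$, so that
\begin{equation}\label{jump0}
[V]=O(\ee^{-2|z|})\qquad\text{if }\Theta=0 .
\end{equation}
The jumps on the positive imaginary axis follow by complex conjugation. Their leading term contains only the harmonics $\ee^{-\ii\theta}$ and $\ee^{-3\ii\theta}$.

Now use the Cauchy--Heine argument. Put $y=\ii z$, and let $V$ equal $V^+$ for $\im y>0$ and $V^-$ for $\im y<0$. For a large fixed $y_1$, the function
\[
V+\frac1{2\pi\ii}\int_{|y'|>y_1}\frac{[V](y')}{y'-y}\,\dd y'
\]
(with $y'$ real) has no jump for $|y|>2y_1$ and is bounded there. It is thus analytic at infinity. Expanding the kernel shows that, in sectors about the imaginary $y$-axis, $V$ has an asymptotic series $\sum V_n(\theta)y^{-n}$ with
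\begin{equation}\label{late}
V_n(\theta)=\frac1{2\pi\ii}\int_{|y'|>y_1}[V](y')\,y'^{\,n-1}\dd y'+O(C^n)\qquad(n\ge1),
\end{equation}
uniformly for $|\im\theta|\le1$. The series may be differentiated term by term. In the variable $y$, equation \eqref{inner} becomes \eqref{rec}, and \eqref{norm} supplies the normalisation chosen there. Hence $V_n=\sum_kv_{n,k}\ee^{\ii k\theta}$.

The $\ee^{\ii\theta}$ component of \eqref{jump} is $\ee^{-2y}(-\frac18\ii\Theta y^3+O(y^2))$. So \eqref{late} yields
\begin{equation}\label{growth}
\frac{2^nv_{n,1}}{(n+2)!}\to\Lambda=-\frac{\Theta}{128\pi},\qquad\sum_k|v_{n,k}|\le C\,2^{-n}(n+2)!\,,
\end{equation}
where analyticity in $\theta$ controls the sum over $k$. In particular $\Lambda$ exists and $\Theta$ is real. If $\Theta=0$, then \eqref{jump0} gives the much smaller bound
\begin{equation}\label{growth0}
|v_{n,1}|\le C\,2^{-n}(n-1)!\,.
\end{equation}

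\subsection{Positivity}

\begin{lemma}\label{lem:pos}
$\Lambda>0$.
\end{lemma}

\begin{proof}
By \eqref{growth} the Borel transforms
\[
B_k(p)=\sum_{n\ge0}\frac{v_{n,k}\,p^{\,n-1/2}}{(n-\frac12)!}
\]
converge for $0<p<2$. For each $p_1<2$ we have $\sum_k|B_k|\le Cp^{-1/2}$ on $(0,p_1]$. The transform turns $\partial_y$ into $-p$ and products into convolutions over $[0,p]$. Thus \eqref{rec} becomes
\begin{equation}\label{borel}
(k-1-p)^2(k+1-p)^2B_k=\tfrac3{10}\sum_{k_1+\dots+k_5=k}B_{k_1}*\dots*B_{k_5}.
\end{equation}

I claim that every $B_k$ is non-negative on $(0,2)$. Since $B_{\pm1}\sim(\pi p)^{-1/2}$, these two are positive on some interval $(0,p_0]$. So wherever $B_k(p)<0$ with $p\le p_1$, either $|k|\ge3$ or $p\ge p_0$. In both cases, as $k$ is odd, the multiplier in \eqref{borel} is bounded below by a positive constant independent of $k$. Let $\beta=\sum_k\max(-B_k,0)$. A product can be negative only if one of its factors is, and so
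\[
\beta\le C\,\beta*\Bigl(\sum_k|B_k|\Bigr)^{*4}\le C'\int_0^p\beta\qquad\text{on }(0,p_1].
\]
Gronwall's inequality gives $\beta=0$, which proves the claim.

We may now discard terms from \eqref{borel} to obtain
\[
p^2(2-p)^2B_1\ge3\,B_1*B_1*B_1*B_{-1}*B_{-1}.
\]
The functions $B_{\pm1}$ are analytic, non-negative and not identically zero, so they are positive almost everywhere. By Fatou's lemma the right-hand side stays away from zero as $p\uparrow2$. Hence
\[
B_1(p)\ge C^{-1}(2-p)^{-2}\qquad\text{near }p=2 .
\]
If $\Lambda=0$, then \eqref{growth0} gives $B_1=O((2-p)^{-1})$. If $\Lambda<0$, then \eqref{growth} gives $B_1\to-\infty$. Both contradict this bound.
\end{proof}

\section{Fronts, snakes and ladders}\label{sec:snake}

\subsection{The pinning interval}

By \eqref{flux}, $\pi\Psi_0-S(P)=O(\epsilon^6)$ for $|\delta|\le2M\epsilon^4$. Cauchy's estimate in $r$, together with \eqref{SP} and \eqref{psi}, gives
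\[
\partial_r\Psi=-\tfrac12\epsilon\,(1+O(\epsilon))\qquad\text{for }|\delta|\le M\epsilon^4,\ |\im t|\le1 .
\]
At $r=r_M$ we have $S(P)=0$, so \eqref{flux} gives $\Psi_0=O(\epsilon\,\ee^{-2\pi/\epsilon})$. Hence $\Psi(t,\cdot)$ has exactly one zero in this disc, namely
\[
g(t)=r_M+4\epsilon^{-1}\ee^{-2\pi/\epsilon}\bigl(\Theta\cos2t+o(1)\bigr).
\]
As $\Theta=-128\pi\Lambda<0$, this is \eqref{g}. The estimate holds in a complex strip, so it may be differentiated.

If $t\in[0,\pi)$ and $r=g(t)$, then $\Gamma^-(t)$ lies on $\Gamma^+$. Its orbit is a front, which is monotone because $a^\pm$ increase, and distinct values of $t$ give distinct orbits. Conversely, by Lemma~\ref{lem:window}, a monotone front has $|\delta|<M\epsilon^4$ and has a peak $\Gamma^-(t)$ with $t\in[0,\pi)$. Its distant peaks lie on $\Gamma^+$. Iterating backwards and using the monotonicity of $a^+$ shows that $\Gamma^-(t)=\Gamma^+(t+\chi(t))$, so $\Psi=0$. This proves part~(i).

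\subsection{Localized states}

The remaining step is a planar version of the gluing argument of Beck et al.\ (2009). Fix a small $s$.

By the theorem of Moser (1956), a real-analytic area-preserving map near a saddle with positive multipliers has analytic canonical coordinates in which
\[
T(\xi,\eta)=(\ee^{-\pi\lambda}\xi,\ \ee^{\pi\lambda}\eta),\qquad\lambda=\lambda(I)>0,\quad I=\xi\eta ,
\]
and these may be taken to depend analytically on parameters. Use such coordinates at $P$, with $\xi>0$ on $\Gamma^+$. The composition of $R$ with the exchange $\xi\leftrightarrow\eta$ preserves area and commutes with $T$. It therefore contains only resonant monomials and preserves $I$. Taking $\xi\circ R$ as a new second coordinate keeps the form of $T$ and makes $R$ the exchange.

For bounded $t$, for $r$ near $g(t)$ and for a large fixed $j$, the point $T^j\Gamma^-(t)$ lies in this chart. Its value of $I$ is independent of $j$, is $\pi$-periodic in $t$, and is a non-vanishing multiple of $\Psi$. Since $\partial_r\Psi\ne0$, we can solve for $r=g(t,I)$, which is analytic, is $\pi$-periodic in $t$, and satisfies $g(t,0)=g(t)$. For small $I>0$ define
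\[
N(t,I)=j+\frac{\log(\xi/\eta)}{2\pi\lambda},
\]
evaluated at the same point. This counts the steps from $\Gamma^-(t)$ to the line of symmetry. It is independent of $j$, and $N(t+\pi,I)=N(t,I)-1$.

Suppose that, for a large integer $n$,
\begin{equation}\label{glue}
g(t_1,I)=g(t_2,I)=r,\qquad N(t_1,I)+N(t_2,I)=n .
\end{equation}
Then $T^n\Gamma^-(t_1)=R\Gamma^-(t_2)$. This orbit runs from $Q$ to $RQ$, both of which lie on $a=0$, so it represents a localized state. The second condition in \eqref{glue} can be written as
\[
I=\xi_1\xi_2\,\ee^{-\pi\lambda(n-2j)},
\]
where $\xi_1$, $\xi_2$ and $\lambda$ are positive and analytic up to $I=0$. By the contraction principle it has a unique small solution $I$, which is $O(\ee^{-n/C})$ together with its first two derivatives.

\textit{Snakes.} Take $t_1=t_2=t$, so that the orbit is invariant under $R$. For even $n$ the state is even about a peak. For odd $n$ it is odd about the midpoint of two consecutive peaks. The pairs $(t+\pi,n-2)$ and $(t,n)$ give the same state. The solutions of each parity therefore join into a single curve, parametrised by $L=n\pi+2t$, on which
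\[
r=g(L/2-n\pi/2)+O(\ee^{-L/C})
\]
in $C^2$. The critical points of $g$ are non-degenerate, so part~(ii) follows.

\textit{Ladders.} For small $I$, the function $g(\cdot,I)$ has just two critical points per period: a non-degenerate minimum $t_-(I)$ near $0$ and a non-degenerate maximum $t_+(I)$ near $\pi/2$. For $0\le\vartheta\le1$ put $t_1=(1-\vartheta)t_-+\vartheta t_+$. Let $t_2$ be the point of $[t_+-\pi,t_-]$ at which $g(\cdot,I)$ takes the same value. By the Morse lemma $t_2$ is analytic in $(\vartheta,I)$, including at the endpoints. For each large $n$, \eqref{glue} then gives an arc of localized states parametrised by $\vartheta$.

At $\vartheta=0$ we have $t_2=t_1$ and $2N(t_1,I)=n$. At $\vartheta=1$ we have $t_2=t_1-\pi$ and $2N(t_1,I)=n-1$. The two ends thus lie on opposite snaking curves, within $O(\ee^{-n/C})$ of a left-hand and a right-hand fold respectively. In between, $t_1\not\equiv t_2\pmod\pi$, so the orbit is not invariant under $R$ and the state is neither even nor odd. This proves part~(iii), and with Lemma~\ref{lem:pos} completes the proof of the theorem.\hfill$\square$

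\section{Conclusions}\label{sec:conc}

I have shown that the cubic--quintic Swift--Hohenberg equation has a cusp-shaped pinning region, with its snakes and ladders, all the way down to the codimension-two point $r=s=0$. The hypothesis of a non-degenerate loop of fronts is no longer needed there, and the formal prediction for the width becomes a theorem with a provably positive prefactor.

Several things are not proved. The argument gives no explicit $s_0$ and no rate for the error in \eqref{g}, and I have not evaluated $\Lambda$ numerically. The snaking curves are described only for $L\ge L_0(s)$, so their connection to the small pulses near $r=0$ is not addressed. Nor is temporal stability.

The quadratic--cubic equation is the natural next case. A peak-to-peak map is available there too, but two features used above are special to \eqref{sh}: the symmetry behind \eqref{O4}, and the single sign of the nonlinear term in \eqref{borel}. A substitute for the second would be the main step towards a proof of the results of Chapman \& Kozyreff (2009).

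\section*{References}
{\small
\setlength{\parindent}{0pt}\setlength{\parskip}{3pt}

Beck, M., Knobloch, J., Lloyd, D. J. B., Sandstede, B. \& Wagenknecht, T. 2009 Snakes, ladders, and isolas of localized patterns. \textit{SIAM J. Math. Anal.} \textbf{41}, 936--972.

Bensimon, D., Shraiman, B. I. \& Croquette, V. 1988 Nonadiabatic effects in convection. \textit{Phys. Rev. A} \textbf{38}, 5461.

Bramburger, J. J., Hill, D. J. \& Lloyd, D. J. B. 2026 Localized patterns. \textit{SIAM Rev.} \textbf{68}, 217--292.

Chapman, S. J. \& Kozyreff, G. 2009 Exponential asymptotics of localised patterns and snaking bifurcation diagrams. \textit{Physica D} \textbf{238}, 319--354.

Coullet, P., Riera, C. \& Tresser, C. 2000 Stable static localized structures in one dimension. \textit{Phys. Rev. Lett.} \textbf{84}, 3069.

Dawes, J. H. P. 2010 The emergence of a coherent structure for coherent structures: localized states in nonlinear systems. \textit{Phil. Trans. R. Soc. A} \textbf{368}, 3519.

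Dean, A. D., Matthews, P. C., Cox, S. M. \& King, J. R. 2011 Exponential asymptotics of homoclinic snaking. \textit{Nonlinearity} \textbf{24}, 3323.

Gaiv\~ao, J. P. \& Gelfreich, V. 2011 Splitting of separatrices for the Hamiltonian-Hopf bifurcation with the Swift--Hohenberg equation as an example. \textit{Nonlinearity} \textbf{24}, 677.

Gelfreich, V. 1999 A proof of the exponentially small transversality of the separatrices for the standard map. \textit{Commun. Math. Phys.} \textbf{201}, 155--216.

Gelfreich, V. \& Sauzin, D. 2001 Borel summation and splitting of separatrices for the H\'enon map. \textit{Ann. Inst. Fourier} \textbf{51}, 513--567.

Moser, J. 1956 The analytic invariants of an area-preserving mapping near a hyperbolic fixed point. \textit{Commun. Pure Appl. Math.} \textbf{9}, 673--692.

Moutsinas, G. 2016 Splitting of separatrices in a family of area-preserving maps that unfolds a fixed point at the resonance of order three. arXiv:1612.04752.

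Pomeau, Y. 1986 Front motion, metastability and subcritical bifurcations in hydrodynamics. \textit{Physica D} \textbf{23}, 3--11.

Susanto, H. \& Matthews, P. C. 2011 Variational approximations to homoclinic snaking. \textit{Phys. Rev. E} \textbf{83}, 035201(R).

van den Berg, J. B., Duchesne, G. W. \& Lessard, J.-P. 2025 From heteroclinic loops to homoclinic snaking in reversible systems: rigorous forcing through computer-assisted proofs. arXiv:2507.16798.

van den Berg, J. B. \& Vandervorst, R. C. 2002 Second order Lagrangian twist systems: simple closed characteristics. \textit{Trans. Am. Math. Soc.} \textbf{354}, 1393--1420.

Woods, P. D. \& Champneys, A. R. 1999 Heteroclinic tangles and homoclinic snaking in the unfolding of a degenerate reversible Hamiltonian--Hopf bifurcation. \textit{Physica D} \textbf{129}, 147--170.
\par}

\end{document}
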